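# The number of indecomposable summands of tensor powers in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a finite-dimensional representation of an arbitrary group, or affine group scheme, over an algebraically closed field of characteristic $p>0$. We prove that the number of indecomposable summands of $V^{\otimes n}$ is asymptotic to $\kappa_n\,\omega(n)\,n^{-\delta}(\dim V)^n$. Here $\kappa_n$ is positive and periodic, and $\omega$ is positive, real-analytic and multiplicatively $p^2$-periodic. The exponent $\delta$ is given by a formula in the dimensions of the restricted simple modules of a semisimple group attached to $V$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $\Gamma$ be a group or an affine group scheme over $k$, and $V$ a representation of dimension $d\ge1$. Write $\nu_\Gamma(M)$ for the number of indecomposable summands of $M$, counted with multiplicity, and put $b_n=\nu_\Gamma(V^{\otimes n})$.

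### Previous results

Coulembier, Ostrik and Tubbenhauer [COT] proved that $b_n^{1/n}\to d$. Coulembier, Etingof, Ostrik and Tubbenhauer [CEOT, §1] asked in what generality one has
$$b_n\asymp n^{-\delta}d^n\quad\text{for some }\delta; \tag{1.1}$$
see also [La2]. This is known for finite groups [BK, CEOT, He], and in characteristic zero for reductive groups [Bi, CEO, La2].

For semisimple groups in characteristic $p$, the results known to me all concern tilting modules for $SL_2$.

- For $V=k^2$, (1.1) is proved in [CEOT].
- Sheu [Sh] proved (1.1) for all tilting modules when $p$ is odd.
- For $V=k^2$, an asymptotic formula with a log-periodic amplitude is due to Larsen [La1] and [CEOT] for $p=2$, and to Lahiri and Sheu [LS] for odd $p$.

These proofs use the explicit tilting characters of $SL_2$, and no comparable description is known even for $SL_3$. For the non-tilting $SL_2$-module $\mathrm{Sym}^2k^2$ with $p=2$, [CEOT] remarks that the problem "might be very hard".

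### New results

Let $\Phi$ be a root system, possibly empty, and $S$ the corresponding simply connected semisimple group over $k$. Let $L(\lambda)$, $\lambda\in X_1$, be its restricted simple modules, and put
$$D=\sum_{\lambda\in X_1}\dim L(\lambda),\qquad \delta_p(\Phi)=\tfrac12\bigl(\dim S-\log_pD\bigr).$$

**Theorem A.** *For every $\Gamma$ and $V$ there are a root system $\Phi$, a periodic sequence $\kappa_n>0$, and a real-analytic function $\omega:(0,\infty)\to(0,\infty)$ with $\omega(p^2t)=\omega(t)$, such that*
$$b_n\sim\kappa_n\,\omega(n)\,n^{-\delta_p(\Phi)}\,d^n .$$
*Let $\overline\Gamma$ be the closure of the image of $\Gamma$ in $GL(V)$. If $\overline\Gamma{}^{\,0}_{\rm red}$ is reductive, then $\Phi$ is its root system.*

In particular, (1.1) always holds. In the non-reductive case, $\Phi$ comes from the following analogue of the characteristic zero reductive envelope of André, Kahn and O'Sullivan [AK, OS]. Extending $k$ does not change $b_n$, so the hypothesis on $k$ is harmless.

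**Theorem B.** *Let $k$ be uncountable and $H\subset SL(V)$ a closed subgroup scheme. There are a closed subgroup scheme $G\subset SL(V)$ with $G^0_{\rm red}$ reductive, and $\varepsilon>0$, such that*
$$\nu_H(V^{\otimes n})=\nu_G(V^{\otimes n})+O(e^{-\varepsilon n}d^n).$$
*If $H$ contains the scalar subgroup $\mu_d$, so does $G$.*

**Examples.**

1. For $\Phi=A_1$ we have $D=p(p+1)/2$, so $\delta=1-\log_{p^2}\frac{p+1}2$. This is the exponent of [CEOT, La1, LS]. It now applies to every nontrivial $SL_2$-module.
2. For $SL_3$ we have $\delta=4-\frac12\log_215$ when $p=2$, and $\delta=4-\frac12\log_383$ when $p=3$.
3. Take $\Gamma=GL(V)$, so $\Phi=A_{d-1}$. By Schur–Weyl duality (see [COT]), Theorem A gives the asymptotics of $\sum\dim D^\lambda$, summed over the simple modules of the symmetric group on $n$ letters labelled by partitions with at most $d$ rows.

### Method

Almost all of $V^{\otimes n}$ is tilting and projective over the $r$th Frobenius kernel when $p^{2r}\ll n$ (§§3–4). On such modules, taking the socle over a Frobenius kernel preserves the number of summands (§2). This gives an integral formula in which the unknown tilting characters enter only through one bounded kernel (§5). We pass to a scaling limit in §6, and treat disconnected and non-reduced groups in §7.

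### Conventions

Modules are finite-dimensional unless stated otherwise. We assume $d\ge2$, the case $d=1$ being trivial. The positive constants $C,\varepsilon$ may change from line to line and depend only on the fixed data.

For a finite-dimensional algebra $B$, let $\nu(B)$ be the number of terms in a decomposition of $1$ into primitive orthogonal idempotents. It is unchanged by factoring out a nilpotent ideal, and $\nu_G(M)=\nu(\mathrm{End}_GM)$.

## 2. Deep tilting modules

Let $S$ be simply connected and semisimple of rank $\ell$, with $N$ positive roots. Let $T$ be a maximal torus, $X\supset X_+$ the weights and dominant weights, $W$ the Weyl group and $w_0$ its longest element. Put
$$R=\mathbb Z[X]^W,\qquad\chi(\mu)=\operatorname{ch}\nabla(\mu),\qquad\Delta=\sum_w\operatorname{sgn}(w)e^{w\rho}.$$
A superscript $(r)$ denotes Frobenius twist.

The Frobenius kernel $S_r$ has order $p^{r\dim S}$. Its simple modules are the $L(\lambda)$ with $\lambda$ in the set $X_r$ of $p^r$-restricted weights. By Steinberg's tensor product theorem,
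$$\Lambda_j:=\sum_{\lambda\in X_j}\operatorname{ch}L(\lambda)^*=\Lambda\,\Lambda^{(1)}\cdots\Lambda^{(j-1)},\qquad\Lambda:=\Lambda_1 .$$
Write $\delta=\delta_p(\Phi)$ and $\theta=Dp^{-\dim S}=p^{-2\delta}$.

We use the following standard facts, valid for all $p$ [Ja, II.3, II.4, II.9–11, II.E].

**(J1)** Tilting modules are closed under tensor products, duals and summands, and have no higher cohomology. The characters of the indecomposable ones, $T(\lambda)$, form a basis of $R$.

**(J2)** The Steinberg module $\mathrm{St}_r=L((p^r-1)\rho)$ is self-dual of dimension $p^{rN}$, and projective over $S_r$. Write $\mathrm{st}_r$ for its character. The part of an $S$-module that is $\mathrm{St}_r$-isotypic over $S_r$ is an $S$-direct summand, of the form $\mathrm{St}_r\otimes Y^{(r)}$. Moreover $\mathrm{St}_r\otimes\nabla(\mu)^{(r)}\cong\nabla(p^r(\mu+\rho)-\rho)$.

**(J3)** For $S_rT$-modules, being projective, being injective, and being projective over $S_r$ are equivalent. A projective module is determined by its character. That character equals $\mathrm{st}_r\,g$, where $g$ has nonnegative coefficients. For $\lambda\in X_r$, the injective hull $Q_r(\lambda)$ of $L(\lambda)$ has $W$-invariant character and highest weight $\lambda^\sharp=2(p^r-1)\rho+w_0\lambda$.

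Let $I_r$ be the class of tilting modules that are projective over $S_r$. By (J3), the highest weight of an indecomposable module in $I_r$ lies in $(p^r-1)\rho+X_+$. Conversely, $T((p^r-1)\rho+\mu)$ is a summand of $\mathrm{St}_r\otimes T(\mu)$. So $I_r$ consists of the summands of the modules $\mathrm{St}_r\otimes(\text{tilting})$. By (J2), $M\otimes Y^{(r)}\in I_r$ whenever $M\in I_r$ and $Y$ is tilting.

For every $S$-module $E$,
$$E\otimes I_r\subset I_r\quad\text{for all large }r. \tag{2.1}$$
Indeed, $\mathrm{St}_r\otimes E$ is induced from the module $(p^r-1)\rho\otimes E$ of a Borel subgroup, whose weights are all dominant for large $r$. By Kempf's theorem it has a good filtration, and so does its dual.

It follows that any given short exact sequence of $S$-modules splits after tensoring with a module in $I_r$, for $r$ large.

**Lemma 1.** *Let $S$ act rationally on a finite-dimensional algebra $B$. Then $B/\operatorname{rad}B\cong\prod_i\mathrm{End}(E_i)$ equivariantly, for some $S$-modules $E_i$. For large $r$ and all $Y\in I_r$,*
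$$\nu\bigl((B\otimes\mathrm{End}\,Y)^S\bigr)=\sum_i\nu_S(E_i\otimes Y).$$

*Proof.* The group $S$ is smooth and connected, so it preserves the radical and each simple factor of the quotient. Its action on a factor lifts to a representation because $S$ is simply connected. For large $r$, the surjection $B\to B/\operatorname{rad}B$ splits as a module map after tensoring with $Y$. Hence $(B\otimes\mathrm{End}\,Y)^S\to\prod\mathrm{End}_S(E_i\otimes Y)$ is surjective, and its kernel is nilpotent. ∎

For $\lambda\in X_j$ put
$$\Psi^j_\lambda M=\mathrm{Hom}_{S_j}(L(\lambda),M)^{(-j)},\qquad\Psi^j=\bigoplus_{\lambda\in X_j}\Psi^j_\lambda .$$
By Steinberg's theorem, $\Psi^j$ is the $j$th iterate of $\Psi^1$.

The next lemma replaces Donkin's tensor product formula [Do]. That formula relies on his tilting module conjecture, which can fail for small $p$; see [BNPS].

**Lemma 2.** *There is $c\ge1$ such that, for all $j\ge0$, the functor $\Psi^j$ sends indecomposable modules in $I_{j+c}$ to indecomposable modules in $I_c$.*

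*Proof.* Put $P=\bigoplus_{\lambda\in X_1}T((p-1)\rho+\lambda)$. Comparing highest weights, every indecomposable module in $I_{r+1}$ is a summand of $P\otimes Y^{(1)}$ for some $Y\in I_r$.

Let $B=\mathrm{End}_{S_1}(P)^{(-1)}$. Since $P$ is injective over $S_1$, restriction to the socle identifies $B/\operatorname{rad}B$ with $\prod_\lambda\mathrm{End}(\Psi^1_\lambda P)$. By (2.1) and Lemma 1, there is $c$ such that for all $r\ge c$ and $Y\in I_r$,
$$\Psi^1(P\otimes Y^{(1)})=\Psi^1P\otimes Y\in I_r,\qquad\nu_S(P\otimes Y^{(1)})=\nu_S(\Psi^1P\otimes Y).$$
The additive functor $\Psi^1$ kills no nonzero module. It therefore sends each indecomposable summand of $P\otimes Y^{(1)}$ to an indecomposable module in $I_r$. Now iterate. ∎

Fix such a $c$. For an indecomposable $M\in I_{j+c}$ there is a unique $\lambda\in X_j$ with $\Psi^j_\lambda M\ne0$, which we call the *type* of $M$. Write $\Psi^jM=T(\mu)$. As an $S_jT$-module, $M$ is the injective hull of its socle. Thus
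$$\operatorname{ch}M=\operatorname{ch}Q_j(\lambda)\cdot\operatorname{ch}T(\mu)^{(j)},\qquad M=T(\lambda^\sharp+p^j\mu). \tag{2.2}$$
Since $\lambda^\sharp\in(p^j-1)\rho+X_j$, we have $M\in I_{j+r}$ if and only if $T(\mu)\in I_r$.

Let $U_j:R\to R$ be the linear map that sends $\chi(p^j(\mu+\rho)-\rho)$ to $\chi(\mu)$ for $\mu\in X_+$, and all other Weyl characters to $0$.

**Lemma 3.** *If $P$ is a projective $S_jT$-module with character $\mathrm{st}_j\,g$, where $g\in R$, then $\operatorname{ch}P^{S_j}=(U_jg)^{(j)}$. In particular, for $M\in I_j$,*
$$\operatorname{ch}\Psi^j_\lambda M=U_j\bigl(\operatorname{ch}L(\lambda)^*\cdot\operatorname{ch}M/\mathrm{st}_j\bigr).$$

*Proof.* By (J3) and additivity, it suffices to take $P=\mathrm{St}_j\otimes\nabla(\xi)$. Then $P^{S_j}=\mathrm{Hom}_{S_j}(\mathrm{St}_j,\nabla(\xi))$. Since $\nabla(\xi)$ is indecomposable, (J2) shows that this is $\nabla(\mu)^{(j)}$ if $\xi=p^j(\mu+\rho)-\rho$, and zero otherwise. ∎

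## 3. Mixing on Frobenius kernels

Let $V$ be an $S$-module such that $S\to SL(V)$ has central scheme-theoretic kernel. Put $x=\operatorname{ch}V/d$.

Let $\mathfrak t=\mathrm{Hom}(X,\mathbb R)$, with a Euclidean norm. Let $\mathbb T=i\mathfrak t/2\pi i\,\mathrm{Hom}(X,\mathbb Z)$, with Haar measure of mass one. We regard elements of $\mathbb C[X]$ as holomorphic functions of $\eta+u$, where $\eta\in\mathfrak t$ and $u\in\mathbb T$. Let $Z\subset\mathbb T$ be the finite subgroup on which $e^\alpha=1$ for all roots $\alpha$, and let $\|u\|$ be the distance from $u$ to $Z$.

For $|\eta|\le1$,
$$|x(\eta+u)|\le e^{C|\eta|^2-\varepsilon\|u\|^2},\qquad|\Delta(\eta+u)|\le C(|\eta|+\|u\|)^N. \tag{3.1}$$
The second bound follows from the product formula for $\Delta$. For the first, sum over pairs of weights of $V$:
$$|x(\eta+u)|^2=x(\eta)^2-d^{-2}\sum_{\mu,\mu'}e^{\mu+\mu'}(\eta)\bigl(1-\operatorname{Re}e^{\mu-\mu'}(u)\bigr).$$
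Every root is a difference of two weights, because the root vectors act nontrivially. Also $x(\eta)\le e^{C|\eta|^2}$, because the weights sum to zero. The bound follows.

Put $Z_r=\{z\in Z:p^rz=0\}$.

**Lemma 4.** *Uniformly in $r$, in $\lambda,\mu\in X_r$ and in $m\ge p^{2r}$,*
$$\dim\mathrm{Hom}_{S_r}\bigl(L(\lambda),Q_r(\mu)\otimes V^{\otimes m}\bigr)=\frac{d^m\dim L(\lambda)\dim Q_r(\mu)}{p^{r\dim S}}\Bigl(\sum_{z\in Z_r}e^{\mu-\lambda}(z)\,x(z)^m+O\bigl(e^{-\varepsilon m/p^{2r}}\bigr)\Bigr).$$

*Proof.* By Lemma 3 the left side is $d^m(U_rf)(0)$, where
$$f=g\,x^m,\qquad g=\operatorname{ch}L(\lambda)^*\cdot\operatorname{ch}Q_r(\mu)/\mathrm{st}_r .$$
The element $g$ has nonnegative coefficients and weights of size $O(p^r)$. Its value at zero is $g(0)=p^{-rN}\dim L(\lambda)\dim Q_r(\mu)$.

Let $\partial$ be the homogeneous differential operator of order $N$ defined by
$$\partial e^\xi=\prod_{\alpha>0}\frac{\langle\xi,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}\,e^\xi .$$
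By Weyl's character and dimension formulas, $|W|p^{rN}(U_rf)(0)$ is the sum of the coefficients of $\partial(\Delta f)$ over $p^rX$. Hence
$$(U_rf)(0)=|W|^{-1}p^{-r(N+\ell)}\sum_{u\in\mathbb T,\ p^ru=0}\partial(\Delta f)(u).$$

At $z\in Z_r$ the function $\Delta$ vanishes to order $N$. So
$$\partial(\Delta f)(z)=|W|\,e^\rho(z)f(z)=|W|\,g(0)\,e^{\mu-\lambda}(z)\,x(z)^m,$$
using $e^{2\rho}(z)=e^{p^r\rho}(z)=1$. These points give the main term.

At any other point $u$, apply (3.1) and Cauchy's estimate on a ball of radius $m^{-1/2}$. On that ball $|g|\le Cg(0)$, so
$$|\partial(\Delta f)(u)|\le Cg(0)\,(1+\sqrt m\,\|u\|)^Ne^{-\varepsilon m\|u\|^2}.$$
These points are $|Z|p^r$-torsion points outside $Z$. Their total contribution is therefore $O(g(0)e^{-\varepsilon m/p^{2r}})$. ∎

For every projective $S_r$-module $P$ we deduce
$$\dim\mathrm{Hom}_{S_r}(L(\lambda),P\otimes V^{\otimes m})\le Cp^{-r\dim S}\dim L(\lambda)\,d^m\dim P\qquad(m\ge p^{2r}), \tag{3.2}$$
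$$\sum_{\lambda\in X_r}\dim\mathrm{Hom}_{S_r}(L(\lambda),P\otimes V^{\otimes m})\ge\varepsilon\,\theta^rd^m\dim P\qquad(m\ge Cp^{2r}). \tag{3.3}$$
To see (3.3), note that the sum over $Z_r$ in Lemma 4 is real and depends on $\lambda$ only through the character $e^\lambda|_{Z_r}$. Its mean over all characters of $Z_r$ is $1$, so it is at least $1$ for one of them. Prescribing that character constrains only a bounded number of the $p$-adic digits of $\lambda$.

From now on, $J_r$ denotes the class $I_r$ for the group $SL(V)$. Let $M_{n,r}$ be a maximal $SL(V)$-summand of $V^{\otimes n}$ lying in $J_r$.

**Lemma 5.** *For all $n$ and $r$, we have $1-d^{-n}\dim M_{n,r}\le2e^{-\varepsilon n/p^{2r}}$.*

*Proof.* In this proof $S=SL(V)$. For $0\ne z\in Z$, the number $x(z)$ is a nontrivial $d$th root of unity. Apply Lemma 4 to $V^*$ with $\lambda=0$, and sum over $d$ consecutive exponents. This gives the following bound on composition multiplicities, for $m\ge Cp^{2r}$:
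$$\sum_{i=0}^{d-1}d^{-m-i}\,[V^{\otimes(m+i)}:L(\mu)]_{S_r}\ \ge\ p^{-r\dim S}\,[k[S_r]:L(\mu)]_{S_r}. \tag{3.4}$$

Consider the Markov chain on indecomposable tilting modules that starts at $k$ and moves from $M$ to a summand of $M\otimes V$, chosen with probability proportional to dimension (compare [BDLT]). Each $J_r$ is absorbing. Let $\tau_r$ be its hitting time.

The quantity to be bounded is $\Pr(\tau_r>n)$. It is submultiplicative in $n$, because $J_r$ is a tensor ideal. By Markov's inequality it therefore suffices to prove $\mathbb E\tau_r\le Cp^{2r}$.

By (3.4) and (J2), some $V^{\otimes m}$ has a nonzero summand in $J_c$. So $\mathbb E\tau_c<\infty$.

Now let $r=j+c$ with $j\ge0$. For an $S_{r+1}$-module $P$ put
$$F(P)=\dim\mathrm{St}_{c+1}\sum_{\lambda\in X_j}\dim Q_j(\lambda)\,\dim\mathrm{Hom}_{S_{c+1}}(\mathrm{St}_{c+1},\Psi^j_\lambda P).$$
Suppose that $P\in J_r$ is indecomposable and $F(P)\ne0$. By Lemma 2 and (J2), $\Psi^jP$ is $\mathrm{St}_{c+1}$-isotypic. By (2.2), $P\in J_{r+1}$ and $F(P)=\dim P$. So on $J_r$, the function $F$ is a lower bound for the dimension of the part lying in $J_{r+1}$.

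Fix $M\in J_r$. The function $A\mapsto F(M\otimes A)$ is nonnegative. It is additive on exact sequences of $S_{r+1}$-modules, because $M$ is $S_j$-projective and $\mathrm{St}_{c+1}$ is $S_{c+1}$-projective. For $A=k[S_{r+1}]$ the module $M\otimes A$ is free, so
$$F(M\otimes A)=\dim M\cdot p^{j\dim S+2(c+1)N}=p^{-(c+1)\ell}\dim(M\otimes A).$$
By (3.4) for $r+1$, the chain started anywhere in $J_r$ reaches $J_{r+1}$ within $Cp^{2r}$ steps with probability at least $p^{-(c+1)\ell}/d$. Hence $\mathbb E(\tau_{r+1}-\tau_r)\le Cp^{2r}$. Summing over $r$ finishes the proof. ∎

## 4. Subgroups of $SL(V)$ and the proof of Theorem B

Let $G\subset SL(V)$ be a closed subgroup scheme. By Richardson's theorem [Ri], $G^0_{\rm red}$ is reductive if and only if $SL(V)/G^0_{\rm red}$ is affine. The map $SL(V)/G^0_{\rm red}\to SL(V)/G$ is finite and surjective, so this is equivalent to $SL(V)/G$ being affine. In that case induction from $G$ to $SL(V)$ is exact [Ja, I.5.13].

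Splitting exact sequences by tensoring with Steinberg modules is a familiar device; see for example [BEO]. We need a version for subgroups.

**Lemma 6.** *Suppose $G^0_{\rm red}$ is reductive. Given a short exact sequence of $G$-modules, there is $r$ such that the sequence splits after tensoring with any $M\in J_r$.*

*Proof.* Let $E\to E'$ be the surjection. Let $A\subset\mathrm{Hom}(E',E)$ be the preimage of $k\cdot\mathrm{id}_{E'}$. It suffices to split $A\otimes M\to M$.

By exactness of induction, some finite-dimensional $SL(V)$-submodule $A'\subset\mathrm{Ind}\,A$ maps onto the constants $k\subset\mathrm{Ind}\,k$. Evaluation at the identity factors $A'\to k$ through a $G$-map $A'\to A$. Finally, $A'\otimes M\to M$ splits for large $r$, by (2.1). ∎

**Lemma 7.** *Let $S\to SL(V)$ have central kernel. Every module in $J_r$ is projective over $S_r$. For large $r$, its restriction to $S$ lies in $I_r$.*

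*Proof.* The first statement holds because $S_r\to SL(V)_r$ has diagonalizable kernel.

Choose $a$ such that $\bigwedge^iV\otimes I_a\subset I_a$ for all $i$. Every tilting $SL(V)$-module $M$ is a summand of a sum of tensor products of exterior powers. So $\mathrm{End}(\mathrm{St}_a)\otimes M$ is tilting for $S$.

The trace $\mathrm{End}(\mathrm{St}_a)\to k$ is a surjection of modules for the image of $S$. By Lemma 6, for large $r$ each $M\in J_r$ is an $S$-summand of $\mathrm{End}(\mathrm{St}_a)\otimes M$. ∎

The next argument is in the spirit of van der Kallen [vdK].

**Lemma 8.** *Let $E$ be an $SL(V)$-module and $\mathfrak a\subset\mathrm{Sym}\,E$ a stable ideal. For large $r$, we have $H^i(SL(V),\mathfrak a\otimes M)=0$ for all $i>0$ and $M\in J_r$.*

*Proof.* Call a rational module $A$, possibly infinite-dimensional, *$r$-acyclic* if $H^{>0}(SL(V),A\otimes M)=0$ for all $M\in J_r$. This property is preserved by extensions, cokernels of injections, summands and direct limits. It is also preserved by tensoring with any $E'$ such that $E'\otimes J_r\subset J_r$.

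Put $\tilde E=E\oplus k$ and $P=\mathrm{Sym}\,\tilde E$. Take $r$ so large that all $\bigwedge^i\tilde E$ preserve $J_r$. For $n\ge1$, the Koszul complex resolves $\mathrm{Sym}^n\tilde E$ by the modules $\bigwedge^i\tilde E\otimes\mathrm{Sym}^{n-i}\tilde E$ with $i\ge1$. By induction on $n$, $P$ is $r$-acyclic.

The homogenization $\mathfrak a^h\subset P$ of $\mathfrak a$ has an equivariant graded resolution by modules $P\otimes E'$ with $E'$ finite-dimensional. By Hilbert's syzygy theorem, some kernel in this resolution is free over $P$. Filter that kernel by the submodules generated in degrees $\le i$. The filtration is finite, and its quotients again have the form $P\otimes E'$.

Only finitely many modules $E'$ are involved, so $\mathfrak a^h$ is $r$-acyclic for large $r$. Finally, $\mathfrak a$ is the union of the modules $\mathfrak a\cap\mathrm{Sym}^{\le n}E\cong\mathfrak a^h_n$. ∎

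*Proof of Theorem B.* Write $\mathbf S=SL(V)$, and let $A=k[\mathbf S]^H$ with $\mathbf S$ acting by left translation. This algebra need not be finitely generated. Following O'Sullivan's approach in characteristic zero [OS], choose a maximal proper $\mathbf S$-stable ideal $\mathfrak m$ and put $B=A/\mathfrak m$.

*Step 1: $B=k[\mathbf S/G]$ with $\mathbf S/G$ affine* (compare [Ma]). Since $B$ has countable dimension and $k$ is uncountable, $B$ has a $k$-point $o$. The orbit map of $o$ gives an equivariant homomorphism $B\to k[\mathbf S]$. It is injective by the maximality of $\mathfrak m$.

The algebra $B$ is the directed union of its finitely generated stable subalgebras $B'$. The scheme-theoretic stabilizers of $o\in\operatorname{Spec}B'$ decrease as $B'$ grows. So they all equal one subgroup scheme $G$ once $B'$ contains a suitable $B_0$. For such $B'$, the orbit map $\mathbf S/G\to\operatorname{Spec}B'$ is a dominant immersion into an integral scheme, hence an open immersion.

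Let $\mathfrak b\subset B_0$ be the radical ideal of the complement of the orbit. It is nonzero and stable, so $\mathfrak bB=B$. Hence $\mathfrak bB'=B'$ for all large $B'$, and then $\operatorname{Spec}B'\to\operatorname{Spec}B_0$ lands in $\mathbf S/G$.

Thus the dense open immersion $\mathbf S/G\to\operatorname{Spec}B'$ has a retraction. It is therefore closed, and so an isomorphism. It follows that $\mathbf S/G=\operatorname{Spec}B$, and $G^0_{\rm red}$ is reductive. If $\mu_d\subset H$, then $\mu_d$ acts trivially on $A$, so $\mu_d\subset G$.

*Step 2: comparing endomorphisms.* For every $\mathbf S$-module $M$, Frobenius reciprocity gives an algebra homomorphism
$$\mathrm{End}_HM=(A\otimes\mathrm{End}\,M)^{\mathbf S}\longrightarrow(B\otimes\mathrm{End}\,M)^{\mathbf S}=\mathrm{End}_GM. \tag{4.1}$$
Let $f$ lie in the kernel. The non-leading coefficients of its characteristic polynomial lie in $A^{\mathbf S}\cap\mathfrak m=k\cap\mathfrak m=0$. So the kernel is nil, hence nilpotent.

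Choose a finite-dimensional submodule $E\subset A$ whose image generates $B$, and write $B=\mathrm{Sym}\,E/\mathfrak a$. By Lemma 8, for a fixed large $r$ and all $M\in J_r$, the map $(\mathrm{Sym}\,E\otimes\mathrm{End}\,M)^{\mathbf S}\to\mathrm{End}_GM$ is surjective. It factors through (4.1), so (4.1) is surjective too.

Hence $\nu_H(M)=\nu_G(M)$ for all $M\in J_r$. Take $M=M_{n,r}$ and apply Lemma 5. ∎

## 5. The order of growth for semisimple groups

In §§5–6, $S\to SL(V)$ has central kernel. If $S$ is trivial, all the statements are immediate, with $\delta=0$ and $\psi=1$.

**Lemma 9.**

*(a) For all $S$-modules $A$ and all $n\ge1$, we have $\nu_S(A\otimes V^{\otimes n})\le Cn^{-\delta}d^n\dim A$, with $C$ independent of $A$.*

*(b) Let $y\ne0$ lie in the coroot lattice, and let $a\in\mathbb Z$. The number of summands $T(\lambda)$ of $V^{\otimes n}$ with $\langle\lambda,y\rangle=a$ is $o(n^{-\delta}d^n)$.*

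*Proof.* (a) Put $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$, and let $s$ be maximal with $p^{2s}\le n_2$. By Lemmas 5 and 7,
$$V^{\otimes n_1}=\bigoplus_{r=0}^sP_r,\qquad P_r\text{ projective over }S_r,\qquad\dim P_r\le Ce^{-\varepsilon p^{2(s-r)}}d^{n_1}.$$
The number of summands of $A\otimes P_r\otimes V^{\otimes n_2}$ is at most the length of its $S_r$-socle. By (3.2), this length is at most $C\theta^rd^{n_2}\dim A\dim P_r$. Now (a) follows from
$$\sum_{r\le s}\theta^re^{-\varepsilon p^{2(s-r)}}\le C\theta^s\le Cn^{-\delta}.$$

(b) We may assume that $y$ is primitive. By (J3), a summand $T(\lambda)$ of $P_r\otimes V^{\otimes n_2}$ contains an $S_r$-submodule $L(\mu)$ with $\mu^\sharp\equiv\lambda\pmod{p^rX}$. The condition on $\lambda$ thus prescribes $\langle\mu,w_0y\rangle$ modulo $p^r$.

Whatever the earlier digits of $\mu$ are, this excludes at least one value of the next digit. So the sum of $\dim L(\mu)$ over the permitted $\mu$ is at most $(D-1)^r$. Repeat the proof of (a) with $\theta$ replaced by the smaller number $(D-1)p^{-\dim S}$. ∎

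### An integral formula

Define linear functionals on $R\otimes\mathbb C$ by
$$\nu(\operatorname{ch}T(\lambda))=1,\qquad\nu_2(\operatorname{ch}T(\lambda))=(\dim T(\lambda))^2 .$$
Let $\varrho$ be either of them. Then $|\varrho(\operatorname{ch}M)|\le(\dim M)^2$ for every tilting module $M$.

We claim that $|\varrho(\chi(\mu))|\le Ce^{C|\mu|}$. The ring $R$ is a polynomial ring in the characters $x_1,\dots,x_\ell$ of the fundamental tilting modules. Let $d_1,\dots,d_\ell$ be their dimensions. Monomials in the $x_i$ are characters of tilting modules, so Cauchy's coefficient estimate gives
$$|\varrho(f)|\le2^\ell\sup_{|x_i|\le2d_i^2}|f| .$$
The map $(x_1,\dots,x_\ell)$ from the complex torus to $\mathbb C^\ell$ is finite, so the preimage of this polydisc is compact. On that compact set $|\chi(\mu)|\le Ce^{C|\mu|}$, which proves the claim.

Fix $\eta\in\mathfrak t$ so deep in the dominant chamber that, for both choices of $\varrho$, the series
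$$\beta_\varrho(u)=\sum_{\mu\in X_+}\varrho(\chi(\mu))\,e^{-\mu-\rho}(\eta+u)$$
converges absolutely. It defines a continuous function on $\mathbb T$.

The coefficient of $\chi(\mu)$ in $U_jf$ is the coefficient of $e^{p^j(\mu+\rho)}$ in $\Delta f$. Fourier inversion therefore gives
$$\varrho(U_jf)=\int_{\mathbb T}(\Delta f)(p^{-j}\eta+u)\,\beta_\varrho(p^ju)\,du. \tag{5.1}$$

Suppose that $j$ is large, that $m\ge p^{2j}$, and that $f$ satisfies
$$|f(p^{-j}\eta+u)|\le K_0\,p^{-jN}D^j(1+p^j\|u\|)\qquad(u\in\mathbb T).$$
Insert (3.1) into (5.1), and rescale by $p^j$ around each point of $Z$. Since $D^jp^{-j(2N+\ell)}=\theta^j$, we obtain
$$|\varrho(U_j(fx^m))|\le K_0\,\theta^je^{Cm/p^{2j}}. \tag{5.2}$$

We will verify the hypothesis on $f$ using two bounds. First, $|\Lambda_j(p^{-j}\eta+u)|\le CD^j$, because the weights of $\Lambda_j$ are $O(p^j)$. Second, let $M\in I_j$ be a summand of $V^{\otimes m}$, and write $\operatorname{ch}M=d^m\,\mathrm{st}_j\,g_M$. Then for $\eta'\in\mathfrak t$ with $|\eta'|\le p^j$,
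$$|g_M(p^{-j}\eta'+u)|\le g_M(p^{-j}\eta')\le p^{-jN}e^{C|\eta'|^2m/p^{2j}}. \tag{5.3}$$
The first inequality follows from (J3). The second follows from (3.1), since on $\mathfrak t$ we have $\operatorname{ch}M\le d^mx^m$ and, by convexity, $\mathrm{st}_j\ge p^{jN}$.

**Lemma 10.** *We have $\nu_S(V^{\otimes n})\ge\varepsilon n^{-\delta}d^n$.*

*Proof.* We may assume that $n$ is large. Take $n_1,n_2,s$ as in Lemma 9. Put $j=s-h$ and $M=M_{n_1,j+c}$, where $h$ is fixed so large that $\dim M\ge d^{n_1}/2$ and that (3.3) applies with $(r,m)=(j,n_2)$.

By Lemma 7 and (2.1), $M\otimes V^{\otimes n_2}\in I_{j+c}$. By Lemma 2, the module $Y=\Psi^j(M\otimes V^{\otimes n_2})$ is tilting and $\nu_S(Y)\le\nu_S(V^{\otimes n})$.

By (3.3), $\dim Y\ge\varepsilon\theta^jd^n$. By Lemma 3, $\operatorname{ch}Y=d^nU_j(\Lambda_jg_Mx^{n_2})$, so (5.2) and (5.3) give $\nu_2(\operatorname{ch}Y)\le C\theta^jd^n$. By Cauchy–Schwarz,
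$$\nu_S(Y)\ge\frac{(\dim Y)^2}{\nu_2(\operatorname{ch}Y)}\ge\varepsilon\theta^jd^n\ge\varepsilon n^{-\delta}d^n.\qquad∎$$

## 6. The scaling limit

For $\mathcal C\subset X$, let $\nu_{\mathcal C}(M)$ be the number of summands of $M$ of the form $T(\lambda)$ with $\lambda\in\mathcal C$.

**Proposition 11.** *There is a real-analytic function $\psi:(0,\infty)\to(0,\infty)$ with $\psi(p^2t)=\theta\psi(t)$ and the following property. For every $S$-module $E$, every $a\ge0$ and every coset $\mathcal C$ of $p^a\mathbb Z\Phi$ in $X$, there is a periodic sequence $\kappa_n$ such that*
$$\nu_{\mathcal C}(E\otimes V^{\otimes n})=(\kappa_n+o(1))\,\psi(n)\,d^n.$$

*Proof.* We have $p^{a'}X\cap\mathbb Z\Phi\subset p^a\mathbb Z\Phi$ for large $a'$. So, after enlarging $a$, we may take $\mathcal C$ to be a coset of $p^aX\cap\mathbb Z\Phi$.

Let $j\ge a$. By (2.2), an indecomposable module in $I_{j+c}$ has highest weight in $\mathcal C$ exactly when two conditions hold: it has a prescribed central character, and the first $a$ digits of its type form a prescribed weight $\lambda_{\mathcal C}\in X_a$. By Lemmas 2 and 3, for all $M\in I_{j+c}$,
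$$\nu_{\mathcal C}(M)=\nu\bigl(U_j(\Lambda'_j\,\mathrm{pr}(\operatorname{ch}M)/\mathrm{st}_j)\bigr),\qquad\Lambda_j'=\operatorname{ch}L(\lambda_{\mathcal C})^*\prod_{a\le i<j}\Lambda^{(i)}. \tag{6.1}$$
Here $\mathrm{pr}$ is the projection onto the prescribed central character. It is an average of translations by elements of $Z$, weighted by roots of unity. The bounds in §5 are invariant under these translations, so they also apply to (6.1).

Put $\sigma_r=p^{-2rN}\mathrm{st}_r^2$ and
$$B(n)=d^{-n}\nu_{\mathcal C}(E\otimes V^{\otimes n}),\qquad B_r(n)=p^{-2rN}d^{-n}\nu_{\mathcal C}(\mathrm{St}_r^{\otimes2}\otimes E\otimes V^{\otimes n}).$$
We first find the limit of $B_r$, and then compare $B_r$ with $B$.

*Step 1: the limit of $B_r$.* We have $\Delta\,\mathrm{st}_j=\Delta^{(j)}$ and $\mathrm{st}_{j+c}=\mathrm{st}_j\,\mathrm{st}_c^{(j)}$. So for large $j$, (2.1), (5.1) and (6.1) give
$$B_{j+c}(n)=p^{-2jN}\int_{\mathbb T}(\Delta\sigma_c)(\eta+p^ju)\,\beta_\nu(p^ju)\,\bigl[\Lambda_j'\,\mathrm{pr}(\operatorname{ch}E\cdot x^n)\bigr](p^{-j}\eta+u)\,du.$$

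Let $j\to\infty$ with $n/p^{2j}\to\tau>0$. Divide $\mathbb T$ according to the nearest point $z\in Z$. Write $u=z+p^{-j}v$ with $v\in i\mathfrak t$, and put $w=\eta+v$. Define
$$q(w)=d^{-1}\sum_\mu\langle\mu,w\rangle^2,$$
summed over the weights of $V$. This form is positive definite on $\mathfrak t$.

For $z'\in Z$ with $|x(z')|<1$, the value $x(z'+p^{-j}w)^n$ tends to $0$. If $|x(z')|=1$, it equals $x(z')^n(e^{\tau q(w)/2}+o(1))$. Thus
$$\mathrm{pr}(\operatorname{ch}E\cdot x^n)(z+p^{-j}w)=c_{z,n}\,e^{\tau q(w)/2}+o(1),$$
where $c_{z,n}$ has period dividing $|Z|$ in $n$.

Next we claim that, for some constant $\gamma_z$,
$$D^{-j}\Lambda'_j(z+p^{-j}w)\longrightarrow\gamma_z\,\Pi(w),\qquad\Pi(w)=\prod_{i\ge1}D^{-1}\Lambda(p^{-i}w).$$
If $z$ has $p$-power order, this follows from the product formula for $\Lambda'_j$, since $p^iz=0$ for large $i$. Otherwise $p^iz\ne0$ for all $i$. Then $|\Lambda(p^iz)|\le(1-\varepsilon)D$, because $0$ and the fundamental weights occur in $\Lambda$. In that case the claim holds with $\gamma_z=0$.

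By (3.1), the rescaled integrands are dominated by a Gaussian. Therefore $\theta^{-j}B_{j+c}(n)=\kappa_nF(\tau)+o(1)$, where $\kappa_n=\sum_z\gamma_zc_{z,n}$ and
$$F(\tau)=\int_{i\mathfrak t}(\Delta\sigma_c)(\eta+v)\,\beta_\nu(v)\,\Pi(\eta+v)\,e^{\tau q(\eta+v)/2}\,dv. \tag{6.2}$$
The function $F$ is continuous and independent of $E$ and $\mathcal C$.

Taking $E=k$ and summing over all $\mathcal C$ counts the tilting summands of $V^{\otimes n}$. By Lemmas 5 and 7, this count differs from $\nu_S(V^{\otimes n})$ by $O(e^{-\varepsilon n}d^n)$. We call it the *total count*. Its coefficient is
$$\kappa_n^0=\lim_{j\to\infty}\sum_{z\in Z,\ |x(z)|=1}x(z)^nD^{-j}\Lambda_j(z).$$
The sum runs over a subgroup of $Z$ on which $x$ is a character, so $\kappa_n^0\ge0$ by orthogonality.

*Step 2: comparing $B_r$ with $B$.* Let $s\to\infty$, with $t=n/p^{2s}$ in a fixed compact subset of $(0,\infty)$. We claim that
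$$\lim_{l\to\infty}\ \limsup_{s\to\infty}\ \sup_n\ \theta^{-s}\,|B(n)-B_{s-l+c}(n)|=0. \tag{6.3}$$

Fix a large $h$, and put $j=s-h$. Write $n=n_1+n_2$ as before, and let $M=M_{n_1,j+c}$. Take $l\ge h+c$, so that $r:=s-l+c\le j$.

By Lemmas 5 and 9(a), replacing the factor $V^{\otimes n_1}$ by $M$ changes each of $B(n)$ and $B_r(n)$ by at most $Ce^{-\varepsilon p^{2h}}\theta^s$. After this replacement both modules lie in $I_{j+c}$. Their normalized counts differ by (6.1) applied to the virtual character
$$(1-\sigma_r)\cdot\operatorname{ch}E\cdot\mathrm{st}_j\,g_M\,x^{n_2}.$$

The function $\sigma_r$ is an average of characters $e^\mu$ with $\mu\in\mathbb Z\Phi$ and $|\mu|\le Cp^r$. Hence
$$|1-\sigma_r(p^{-j}\eta+u)|\le Cp^{r-j}(1+p^j\|u\|).$$
By (5.2) and (5.3), the difference is at most $C_hp^{-l}\theta^s$, where $C_h$ is independent of $l$ and $s$. Let $l\to\infty$ and then $h\to\infty$. This proves (6.3).

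*Step 3: the function $\psi$.* Put $\psi_l(t)=\theta^{-l}F(p^{2l}t)$. Steps 1 and 2 give
$$\lim_{l\to\infty}\ \limsup_{s\to\infty}\ \sup_n\ \bigl|\theta^{-s}B(n)-\kappa_n\psi_l(n/p^{2s})\bigr|=0. \tag{6.4}$$

Apply this first to the total count. Lemma 10 forces $\kappa_n^0>0$ for all $n$. The points $n/p^{2s}$ become dense, so (6.4) shows that $(\psi_l)$ is uniformly Cauchy on compact sets. Its limit $\psi$ is continuous, is positive by Lemma 10, and satisfies $\psi(p^2t)=\theta\psi(t)$ by construction.

Since $\theta^s\psi(n/p^{2s})=\psi(n)$, (6.4) now gives the stated asymptotic formula for all $E$ and $\mathcal C$.

*Step 4: analyticity.* Fix $t_1>0$ and a large $h$. Let $s\to\infty$, put $j=s-h$, and take $M=M_{n_1,j+c}$, where now $n_1\sim t_1p^{2s}$. For real $t>t_1$, take $m\sim(t-t_1)p^{2s}$. Choose both $n_1$ and $m$ divisible by $|Z|$.

By (5.3) and Montel's theorem, the entire functions $w\mapsto p^{jN}g_M(z+p^{-j}w)$, for $z\in Z$, converge along a subsequence. This subsequence does not depend on $t$. Along it, (5.1) and the argument of Step 1 show that $\theta^{-s}d^{-n_1-m}\nu_S(M\otimes V^{\otimes m})$ converges to a function of the form
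$$G_h(t)=\int_{i\mathfrak t}H_h(v)\,e^{p^{2h}(t-t_1)q(\eta+v)/2}\,dv,\qquad|H_h(v)|\le e^{Cp^{2h}}(1+|v|)^N .$$
Thus $G_h$ is holomorphic for $\operatorname{Re}t>t_1$, and $|G_h|\le e^{Cp^{2h}}$ on compact subsets of this half-plane. On compact real intervals, Lemmas 5 and 9(a) give
$$|G_h-\kappa_0^0\psi|\le Ce^{-\varepsilon p^{2h}}.$$

Fix a small disc centred at a real point $t_0>t_1$. Apply the two-constants theorem to $G_{h+1}-G_h$ on its upper and lower halves. The harmonic measure of the diameter tends to $1$ near $t_0$. So on a smaller disc, independent of $h$, we have $|G_{h+1}-G_h|\le Ce^{-\varepsilon'p^{2h}}$ with $\varepsilon'>0$. Hence $G_h$ converges uniformly there, and $\psi$ is analytic at $t_0$. ∎

## 7. Proof of Theorem A

Extend $k$ so that it is uncountable. Let $H$ be the preimage in $SL(V)$ of the image of $\overline\Gamma$ in $PGL(V)$. Then $\mathrm{End}_\Gamma(V^{\otimes n})=\mathrm{End}_H(V^{\otimes n})$.

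If $\overline\Gamma{}^{\,0}_{\rm red}$ is reductive, so is $H^0_{\rm red}$, with the same root system, and we take $G=H$. Otherwise we take $G$ from Theorem B. In both cases $\mu_d\subset G\subset SL(V)$, and $K=G^0_{\rm red}$ is reductive.

Let $\Phi$ be the root system of $K$, let $S$ be the simply connected cover of $[K,K]$, and put $K_1=K\mu_d$. Each of $K$ and $K_1$ is generated by the image of $S$ and a central diagonalizable subgroup. So their indecomposable modules remain indecomposable over $S$.

Call a quantity *negligible* if it is $o(n^{-\delta}d^n)$. For fixed $r$, Lemma 5 allows us to replace $V^{\otimes n}$ by $M_{n,r}$ with negligible error.

The next lemma uses the smoothing argument behind the zero–two law [OrS].

**Lemma 12.** *Let $A$ be a $G$-module on which $\mu_d$ acts trivially. Let $\nu'$ be a function on $G$-modules, additive on direct sums, with $0\le\nu'\le\nu_S$. Then $\nu'(A\otimes V^{\otimes n})-\dim A\cdot\nu'(V^{\otimes n})$ is negligible.*

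*Proof.* The module $k\oplus A$ embeds in a multiple of $k[G]$, which is a quotient of $\mathrm{Sym}(V^{\oplus d})$. Since $\mu_d$ acts trivially, only degrees divisible by $d$ are needed. Also $V^{\otimes i}$ embeds in $V^{\otimes(i+d)}$. Hence $k\oplus A$ is a subquotient of a multiple of a single tensor power of $V$.

Tensor with a nonzero module $Y=M_{m',r}$, with $r$ large. By Lemma 6, $Y\otimes(k\oplus A)$ is a direct summand of a multiple of some $V^{\otimes m}$.

Give the real split Grothendieck ring of $G$ the submultiplicative norm
$$\Bigl\|\sum c_i[M_i]\Bigr\|=\sum|c_i|\dim M_i,$$
where the $M_i$ are distinct indecomposables. Put $v=[V]/d$ and $\alpha=[A]/\dim A$. We have shown that
$$v^m=\varepsilon\,y\,\frac{1+\alpha}2+(1-\varepsilon)\,y',$$
where $y$ and $y'$ have nonnegative coefficients and norm $1$.

By telescoping binomial coefficients,
$$\Bigl\|\Bigl(\frac{1+\alpha}2\Bigr)^i(1-\alpha)\Bigr\|\le2^{1-i}\binom i{\lfloor i/2\rfloor}\longrightarrow0 .$$
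Expanding the powers of $v^m$ binomially therefore gives $\|v^n(1-\alpha)\|\to0$.

Finally, Lemma 9(a) gives $|\nu'(fv^{\lceil n/2\rceil})|\le Cn^{-\delta}\|f\|$ for every $f$. Take $f=v^{\lfloor n/2\rfloor}(1-\alpha)$. ∎

The scheme $G/K_1$ is finite. The module $k[G/K_1]\otimes V^{\otimes n}=\mathrm{Ind}_{K_1}^GV^{\otimes n}$ has at least $\nu_S(V^{\otimes n})$ summands. So Lemmas 9, 10 and 12 give
$$\nu_G(V^{\otimes n})\asymp n^{-\delta}d^n. \tag{7.1}$$
This already proves (1.1) for every $\Gamma$ and $V$.

Let $\psi$ be as in Proposition 11. It remains to prove that
$$\nu_G(V^{\otimes n})=(\kappa_n+o(1))\,\psi(n)\,d^n\quad\text{with }\kappa_n\text{ periodic}. \tag{7.2}$$
Indeed, (7.1) then gives $\kappa_n>0$, and Theorem A follows with $\omega(t)=t^\delta\psi(t)$.

### Step 1: removing outer automorphisms

Let $G'$ be the open normal subgroup of $G$ whose $k$-points act on $K$ by inner automorphisms. We show that $\nu_{G'}(V^{\otimes n})-[G:G']\,\nu_G(V^{\otimes n})$ is negligible.

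Take $M=M_{n,r}$ with $r$ fixed and large. Apply Lemma 6 to the inclusions $k\to k[G/G']$ and $k\to k[G'/K]$. It shows that each $G$-summand $Y$ of $M$ is a summand of $\mathrm{Ind}_{G'}^GY$, and that each $G'$-summand $P$ of $M$ is a summand of $\mathrm{Ind}_K^{G'}P$.

Call an indecomposable $G'$-module *generic* if its stabilizer in $G/G'$ is trivial. An indecomposable $G$-summand $Y$ of $M$ is a summand of $\mathrm{Ind}_{G'}^GP$ for some indecomposable summand $P$ of $Y|_{G'}$. So $Y|_{G'}$ is a sum of at most $[G:G']$ conjugates of $P$, and of exactly that many if $P$ is generic. It therefore suffices to show that the number of non-generic $G'$-summands $P$ of $M$ is negligible.

Fix a maximal torus and a Borel subgroup of $K$. Such a $P$ is a summand of $\mathrm{Ind}_K^{G'}P_0$ for some indecomposable $K$-summand $P_0$ of $P$. By Lemma 7, $P_0$ is tilting. Let $\lambda$ be its highest weight.

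The induced module is the space of sections of an equivariant vector bundle on the finite scheme $G'/K$. The closed points of $G'/K$ have representatives centralizing $K$, so each fibre has the same weights as $P_0$. By Nakayama's lemma, every weight of $P$ is the sum of a weight of $P_0$ and a weight of $k[G'/K]$. So for each dominant cocharacter $y$,
$$\max_{\mu\text{ a weight of }P}\langle\mu,y\rangle=\langle\lambda,y\rangle+O(1). \tag{7.3}$$

A nontrivial element of $G/G'$ that fixes $P$ has a representative $g$ normalizing the torus and the Borel subgroup. Since $g$ is not inner on $K$, it acts nontrivially on the torus. Choose a dominant $y$ with $gy\ne y$ that lies in the coroot lattice or is central. The set of weights of $P$ is $g$-stable, so (7.3) gives $\langle\lambda,y-gy\rangle=O(1)$.

Thus $\lambda$ lies on one of finitely many hyperplanes $\langle\lambda,y'\rangle=a$, where $y'\ne0$ lies in the coroot lattice or is central. In the first case, Lemma 9(b) shows that the number of such summands $P_0$ is negligible.

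In the second case, choose a character $\zeta$ of $K_1/\mu_d$ with $\langle\zeta,y'\rangle\neq0$. Apply Lemma 12 to the group $K_1$ and the modules $\zeta^i$. It shows that the counts on the parallel hyperplanes $\langle\lambda,y'\rangle=a+i\langle\zeta,y'\rangle$, for $0\le i<I$, agree up to negligible errors. Their sum is at most $Cn^{-\delta}d^n$, and $I$ is arbitrary. So each count is negligible.

We may therefore assume that $G=G'$.

### Step 2: removing the central torus

For large $a$, the quotient $\overline G=G/G_a$ by the Frobenius kernel is smooth, with identity component $K^{(a)}$. It acts on $K^{(a)}$ by inner automorphisms. So the central torus of $K^{(a)}$ is central in $\overline G$.

Decompose a faithful $\overline G$-module into weight spaces for this torus. Suitable powers of their determinants define a homomorphism from $G$ onto a torus, which kills $\mu_d$ and has finite kernel on the central torus of $K$. Let $G''$ be its kernel. Then $(G'')^0_{\rm red}=[K,K]$.

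We have $\nu_G=\nu_{G''}$ on $G$-modules, by the argument of [GG]. Indeed, suppose a torus acts on a finite-dimensional algebra $B$. Its invariants surject, with nilpotent kernel, onto the invariants in $B/\operatorname{rad}B$. These contain the diagonal matrices of each simple factor, in a suitable basis. So passing to invariants preserves $\nu(B)$. Apply this to the torus $G/G''$ acting on $B=\mathrm{End}_{G''}M$.

We may therefore assume that $K$ is semisimple. The action of $\overline G$ on $K^{(a)}$ then gives a surjection $\pi:G\to S_{\rm ad}$ that kills $\mu_d$. For every $S_{\rm ad}$-module $Y$, the restriction of $\pi^*Y$ to $S$ is $Y^{(a)}$.

### Step 3: reducing to $S$

Write $\mathrm{Ind}=\mathrm{Ind}_{K_1}^G$. For each of the finitely many cosets $\mathcal C\in X/p^a\mathbb Z\Phi$, fix an indecomposable $M_{\mathcal C}\in I_{a+c}$ with highest weight in $\mathcal C$. Put
$$Y_{\mathcal C}=\Psi^aM_{\mathcal C},\qquad A=\bigotimes_{\mathcal C}\mathrm{End}(Y_{\mathcal C}).$$
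Then $A$ is a tilting $S_{\rm ad}$-module. For each $\mathcal C$ we can write $A=Y_{\mathcal C}\otimes A_{\mathcal C}$ with $A_{\mathcal C}$ tilting.

Fix the class of $n$ modulo $d$, and take $r$ fixed and large. Let $M$ be an indecomposable $K_1$-summand of $M_{n,r}$, with highest weight in $\mathcal C$. Put $Y=\Psi^aM\in I_{r-a}$.

By (2.2), $M$ and $M_{\mathcal C}$ have the same type, and $Y$ and $Y_{\mathcal C}$ have the same central character. So $A_{\mathcal C}\otimes Y$ is an $S_{\rm ad}$-module. Moreover
$$M\otimes A^{(a)}\cong M_{\mathcal C}\otimes(A_{\mathcal C}\otimes Y)^{(a)},$$
because both sides are tilting and have the same character.

The modules $M_{\mathcal C}$ and $M$ also have the same central character. So $M_{\mathcal C}$ becomes a $K_1$-module when $\mu_d$ acts as it does on $V^{\otimes n}$. The tensor identity now gives
$$\pi^*A\otimes\mathrm{Ind}\,M\cong\mathrm{Ind}\,M_{\mathcal C}\otimes\pi^*(A_{\mathcal C}\otimes Y).$$
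The endomorphism algebra of the right side is
$$\bigl(B_{\mathcal C}\otimes\mathrm{End}(A_{\mathcal C}\otimes Y)\bigr)^S,\qquad B_{\mathcal C}=\mathrm{End}_{\ker\pi}(\mathrm{Ind}\,M_{\mathcal C}).$$

Only finitely many algebras $B_{\mathcal C}$ occur, and they do not depend on $r$. By Lemmas 1 and 2, there are fixed $S$-modules $E_{\mathcal C}$ such that, for $r$ large,
$$\nu_G(\pi^*A\otimes\mathrm{Ind}\,M)=\nu_S(E_{\mathcal C}\otimes Y)=\nu_S(E_{\mathcal C}^{(a)}\otimes M).$$
Put $E_{\mathcal C}=0$ for the cosets that never occur.

Decompose $E_{\mathcal C}=\bigoplus_\xi E_{\mathcal C,\xi}$ by central characters $\xi\in X/\mathbb Z\Phi$. By (2.2), tensoring an indecomposable module in $I_r$ with $E_{\mathcal C,\xi}^{(a)}$ shifts the class of the highest weight in $X/p^a\mathbb Z\Phi$ by $p^a\xi$, for every summand of the product. Summing over $M$ therefore gives, up to a negligible error,
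$$\nu_G\bigl(\pi^*A\otimes k[G/K_1]\otimes V^{\otimes n}\bigr)=\sum_{\mathcal C,\xi}\nu_{\mathcal C+p^a\xi}\bigl(E_{\mathcal C,\xi}^{(a)}\otimes V^{\otimes n}\bigr).$$

By Lemma 12, the left side is a fixed positive multiple of $\nu_G(V^{\otimes n})$, up to a negligible error. Proposition 11 applies to each term on the right. This proves (7.2), and with it Theorem A. ∎

**Remark.** The proof gives $\omega(t)=\lim_{l\to\infty}(p^{2l}t)^\delta F(p^{2l}t)$, with $F$ as in (6.2). So $\omega$ depends only on $p$, $\Phi$ and the quadratic form $q$. For fixed $p$ and irreducible $\Phi$, a single function serves for all $\Gamma$ and $V$, up to rescaling its argument.
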